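\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\z{\mathbb{Z}}
\def\c{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\k{\mathfrak{k}}
\def\m{\mathfrak{m}}
\def\LL{\mathfrak{L}}
\def\AA{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\KK{\mathcal{K}}
\def\NN{\mathcal{N}}
\def\WW{\mathcal{W}}
\def\ZZ{\mathcal{Z}}

\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[The area spectrum of minimal surfaces]{The area spectrum of minimal surfaces in $\s^2\times\s^2$ and other symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the areas of the compact minimal Lagrangian surfaces of $\s^2\times\s^2$, taken over all topological types, form a discrete set. This comes from a finiteness theorem valid in every compact locally symmetric space: the branched minimal surfaces of bounded genus and area, and the harmonic maps of bounded energy from a fixed Riemann surface, form finitely many deformation classes. We deduce that the densities of three-dimensional special Lagrangian and associative currents lie in a universal discrete set. We also show that almost every Riemann surface of positive genus has no conformal minimal Lagrangian immersion in $\s^2\times\s^2$ and no conformal minimal immersion in $\s^3$.
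\end{abstract}

\maketitle

\section{Introduction}
The area of a compact complex curve in a K\"ahler manifold depends only on its homology class. Minimal two-spheres in symmetric spaces behave in a similar way: Calabi [C] proved that their area is quantized in round spheres, and Valli [V] did the same for the energy of harmonic two-spheres in unitary groups. For surfaces of positive genus there is no such formula, and it is a basic question whether the values of the area or of the energy can accumulate.

When the ambient space is real analytic, the work of Simon [S] rules out accumulation along smoothly convergent sequences. By the compactness theorem of Choi and Schoen [CS], this settles the question for embedded minimal surfaces of fixed genus in $\s^3$. In general, however, bubbles appear and the conformal structure degenerates. The discreteness of the energy levels for analytic targets is a conjecture attributed to Simon and Lin (see [Li] and [R2]). It is usually stated for maps from $\s^2$, and the same question arises for every compact domain. The results that we know in the presence of bubbling concern low energy levels and particular bubble trees [R1], [R2].

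The question is especially natural for minimal Lagrangian surfaces. Castro and Urbano [CU] described those of $\s^2\times\s^2$ locally as Gauss maps of minimal surfaces of $\s^3$, showed that their least area is $8\pi$, and characterized the simplest examples by their second variation. In $\c\mathbb{P}^2$, the orientable embedded ones have been classified by Luo, Ma and Yin [LMY], while Heller, Pedit and Ouyang [HPO] have obtained immersed ones of large genus from new special Lagrangian cones. The area spectrum of minimal Lagrangian surfaces in products of hyperbolic surfaces is studied by Lowe, Marques and Neves [LMN]. The immersed examples are too numerous to be listed, but one can ask for a classification up to finitely many families below each level of the area. We prove that such a classification exists.

In section 2 we fix the notation and recall how sequences of harmonic maps degenerate. Section 3 contains the main step. We solve the Dirichlet problem for harmonic maps on the neck $zw=t$ and show that the solution is a real analytic function of its boundary values and of $t$, $t\log|t|$ and $1/\log|t|$, regarded as independent variables (Theorem \ref{Th:neck}). We use the loop group method of Dorfmeister, Pedit and Wu [DPW]. Traizet [T] combined this method with the opening of nodes in order to construct examples. Here we need {\em all} the harmonic maps near an arbitrary nodal one, with no nondegeneracy assumption.

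In section 4 we deduce that these maps are parametrized by a set definable in an o-minimal structure, and we obtain our main result (Theorem \ref{Th:finite}):
\begin{quote}
{\em In a compact locally symmetric space, the branched minimal surfaces of genus $g$ and area at most $A$ form finitely many deformation classes and have finitely many areas. The energies of the harmonic maps from a fixed compact Riemann surface form a closed discrete set.}
\end{quote}
The case of an arbitrary analytic target is not settled by our method.

In section 5 we use a recent theorem of Zhang [Z] on pseudoholomorphic curves to remove the restriction on the genus in two situations (Theorems \ref{Th:Lag} and \ref{Th:density}). We also study which conformal structures occur (Theorem \ref{Th:conf}). The results are the following:
\begin{quote}
{\em The areas of the compact minimal Lagrangian surfaces of $\s^2\times\s^2$, or of $\c\mathbb{P}^2$, form a closed discrete set.}
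\end{quote}
\begin{quote}
{\em The densities of all special Lagrangian cones of $\c^3$ and all associative cones of $\r^7$ form a closed discrete set.}
\end{quote}
\begin{quote}
{\em Almost every compact Riemann surface of genus $g\geq1$ has no conformal minimal Lagrangian immersion in $\s^2\times\s^2$ and no conformal minimal immersion in $\s^3$.}
\end{quote}

\section{Harmonic maps and their degenerations}
Throughout the paper $M$ is a compact locally symmetric Riemannian manifold. Its metric, its parallel forms and the harmonic maps from Riemann surfaces into $M$ are real analytic. Compact surfaces are connected and without boundary, unless we say otherwise.

If $u:\Sigma\rightarrow M$ is a harmonic map from a compact Riemann surface, its energy and its Hopf differential are
\[
E(u)=\frac12\int_\Sigma|du|^2,\qquad \Theta(u)=\langle u_z,u_z\rangle\,(dz)^2 .
\]
The latter is holomorphic. We fix $g\geq0$ and denote by $\KK$ one of the following classes of pairs $(\Sigma,u)$, where $\Sigma$ has genus $g$ and $u$ is harmonic:
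\begin{enumerate}[(a)]
\item the pairs with $\Theta(u)=0$;
\item the pairs with $\Theta(u)=0$ and $u^*\omega=0$, for a given parallel $2$-form $\omega$ on $M$;
\item the pairs with $\Sigma$ isomorphic to a given Riemann surface $\Sigma_0$.
\end{enumerate}
The non constant elements of (a) are the {\em branched minimal surfaces}, and for them $E$ is the area. If $\omega$ is the K\"ahler form of a K\"ahler surface, the non constant elements of (b) are the branched minimal Lagrangian surfaces.

A {\em deformation} in $\KK$ is a path $(j_r,u_r)$, $r\in[0,1]$, of complex structures and maps on a fixed surface, all of them in $\KK$. We require it to be continuous, and of class $C^1$ outside a finite set of values of $r$, for the $C^1$ topology. Deformations and reparametrizations generate an equivalence relation on $\KK$, whose classes we call {\em deformation classes}.

Along any such path of harmonic maps, the first variation formula gives
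\begin{equation}\label{first}
\frac{d}{dr}E(u_r)=c\,\Re\int_\Sigma\Theta(u_r)\,\mu_r ,
\end{equation}
where $c\neq0$ is a universal constant and $\mu_r$ is the Beltrami differential tangent to $j_r$. The integral is the pairing of $\Theta(u_r)$ with the velocity of the path in Teichm\"uller space. In (a) and (b) we have $\Theta(u_r)=0$. In (c) that path is constant, since the orbits of the mapping class group are discrete. Hence {\em $E$ is constant on each deformation class}.

We will use the following uniqueness theorem of J\"ager and Kaul [JK]. There is $\rho>0$, smaller than the injectivity radius of $M$, with this property: {\em two harmonic maps from a compact surface with boundary into a geodesic ball of radius $\rho$, which are continuous up to the boundary and agree on it, are equal}.

\vspace{0.3cm}

For $t\in\c$ with $0<|t|<1$, we call {\em neck} the annulus
\[
A_t=\{(z,w)\in\c^2\,/\,zw=t,\ |z|\leq1,\ |w|\leq1\}.
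\]
Let $\Sigma_\infty$ be a compact nodal Riemann surface with $\nu\geq0$ nodes, and with enough marked points to be stable. On its normalization we choose disjoint coordinate discs $|z_j|\leq1$, $|w_j|\leq1$ centred at the two preimages of the $j$-th node, and one more coordinate disc $\Delta$. We also choose smooth Beltrami differentials $\mu_i$, vanishing near all these discs and near the marked points, which give a basis of the infinitesimal deformations of the pointed normalization.

For small $\tau=(\tau_i)$ and $t=(t_j)$, let $\Sigma(\tau,t)$ be the surface obtained by deforming the complex structure by $\sum\tau_i\mu_i$ and replacing the $j$-th pair of discs by $A_{t_j}$. The node is kept if $t_j=0$. This holomorphic family is a universal deformation of the marked surface $\Sigma_\infty$ (see [ACG, Chapter XI]). Shrinking the discs by a rescaling of $z_j$ and $w_j$ only rescales $t_j$.

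\begin{proposition}[{[SU], [P], [CT], [Zh]}]\label{Prop:cpt}
Let $(\Sigma_k,u_k)$ be a sequence in $\KK$ with bounded energy. After passing to a subsequence, there are a nodal surface $\Sigma_\infty$, a continuous map $u_\infty:\Sigma_\infty\rightarrow M$ which is smooth and harmonic on the normalization, and isomorphisms $\Sigma_k\cong\Sigma(\tau_k,t_k)$ with $(\tau_k,t_k)\rightarrow0$, such that:
\begin{enumerate}
\item $u_k\rightarrow u_\infty$ smoothly on compact sets that contain no nodes;
\item for each node, $\displaystyle\lim_{\delta\rightarrow0}\limsup_{k\rightarrow\infty}\,\mathrm{diam}\,u_k(\{|z_j|,|w_j|\leq\delta\})=0$.
\end{enumerate}
\end{proposition}
This is bubble tree convergence together with the absence of connecting necks. The latter is proved in [P] for a fixed conformal structure. For degenerating structures it is proved in [CT] and [Zh], and it holds because the Hopf differentials vanish. To write the convergence in the above form, one marks points on the limit to make it stable, marks the corresponding points on $\Sigma_k$, and uses the universality of the family $\Sigma(\tau,t)$.

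Finally, we need the o-minimality of the real field with restricted analytic functions and the exponential, due to van den Dries and Miller [DM]. Together with cell decomposition [D], it gives the following statement.
\begin{quote}
(O) {\em Let $\ZZ$ be a subset of a compact box of $\r^d$ defined by finitely many equations and inequalities, built from logarithms and from functions that are real analytic near the box. Then $\ZZ$ has finitely many connected components. Two points of the same component are joined in $\ZZ$ by a continuous path which is $C^1$ outside a finite set.}
\end{quote}

\section{Harmonic maps on a neck}
On $A_t$ we use the notation
\[
\ell=-\tfrac12\log|t|,\qquad \zeta=s+i\theta=\log z+\ell,\qquad \partial=\partial/\partial\zeta .
\]
Thus $s=\ell$ on $|z|=1$ and $s=-\ell$ on $|w|=1$. Also $\partial z^m=mz^m$ and $\partial w^m=-mw^m$.

\subsection{A loop group construction}
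Fix $o\in M$. The universal covering of $M$ is a symmetric space $G/K$, with Cartan decomposition $\g=\k\oplus\m$ and $\m=T_oM$. By Ado's theorem we may assume $\g\subset\mathfrak{gl}(n,\r)$, and we regard the elements of $G$ near the identity as matrices. We identify the geodesic ball $U$ of centre $o$ and radius $\rho$ with a ball of $\m$ by $x\mapsto e^x\cdot o$.

Let $F$ be a map from a Riemann surface into $G$. Write $F^{-1}dF=\alpha+\beta+\bar\beta$, where $\alpha$ has values in $\k$ and $\beta$ is a $(1,0)$-form with values in $\m^\c$. Then $F\cdot o$ is harmonic if and only if
\begin{equation}\label{harm}
d\beta+[\alpha\wedge\beta]=0
\end{equation}
(see [DPW]).

Let $\WW$ be the Banach algebra of the series $X=\sum_{k\in\z}X_k\lambda^k$, with $X_k\in\mathfrak{gl}(n,\c)$ and $\|X\|=\sum|X_k|<\infty$. We view them as functions on $|\lambda|=1$. Let $\LL\subset\WW$ be the closed Lie subalgebra defined by $X_k\in\k^\c$ for even $k$ and $X_k\in\m^\c$ for odd $k$. We consider the subspaces
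\[
\begin{array}{l}
\LL_\r=\{X\in\LL\,/\,X_{-k}=\overline{X_k}\hbox{ for all }k\},\\[2pt]
\LL_+=\{X\in\LL\,/\,X_k=0\hbox{ for }k<0,\ X_0\in i\k\},\\[2pt]
\LL_-=\{X\in\LL\,/\,X_k=0\hbox{ for }k\geq0\},
\end{array}
\]
and the projection $\Pi X=\sum_{k\leq-2}X_k\lambda^k$. We have $\LL=\LL_\r\oplus\LL_+$, and the component of $X$ in $\LL_\r$ is
\[
\Re X_0+\sum_{k>0}\left(X_{-k}\lambda^{-k}+\overline{X_{-k}}\lambda^k\right).
\]
By the Campbell-Hausdorff formula and the inverse function theorem, for small $X,Y\in\LL$ there is a unique factorization
\begin{equation}\label{Iw}
e^Xe^Y=e^{Z}e^{Z_+},\qquad Z\in\LL_\r,\quad Z_+\in\LL_+,
\end{equation}
with $Z$ and $Z_+$ small. They depend real analytically on $(X,Y)$. We define
\[
\Gamma(X,Y)=e^{Z(1)}\cdot o\in U\subset\m .
\]
This map is real analytic near the origin, $\Gamma(0,0)=0$, and
\begin{equation}\label{dGamma}
d\Gamma_0(X,Y)=2\,\Re\sum_{k>0\ \mathrm{odd}}(X_{-k}+Y_{-k}).
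\end{equation}

The next result is the construction of [DPW], in a form adapted to an annulus.
\begin{proposition}\label{Prop:DPW}
Let $D\in\LL_\r$ satisfy $D(1)=0$, and let $p:A_t\rightarrow\LL_-$ be continuous and holomorphic in the interior. Assume that $\ell D$ and $p$ are small enough for {\rm(\ref{Iw})} to apply, and that
\begin{equation}\label{pot}
\Pi\left(e^{-p}\,\partial e^{p}-i\,e^{-p}De^{p}\right)=0 .
\end{equation}
Then $u=\Gamma(-isD,p):A_t\rightarrow U$ is harmonic.
\end{proposition}
\begin{proof}
Choose a local branch of $\theta$, and apply (\ref{Iw}) to $e^{-isD}e^p$. The holomorphic map $Q=e^{-i\zeta D}e^p$ is then written as $Q=FF_+$, with $F=e^{\theta D}e^Z$ and $F_+=e^{Z_+}$. Therefore
\[
F^{-1}dF=F_+(Q^{-1}dQ)F_+^{-1}-dF_+\,F_+^{-1}.
\]
By (\ref{pot}), the $(1,0)$-form
\[
Q^{-1}dQ=\left(e^{-p}\partial e^p-ie^{-p}De^p\right)d\zeta
\]
contains no power of $\lambda$ below $\lambda^{-1}$. The loops $F_+^{\pm1}$ contain no negative powers. So $F^{-1}dF$ contains no power below $\lambda^{-1}$, and the coefficient $\beta$ of $\lambda^{-1}$ is a $(1,0)$-form. Since $F^{-1}dF$ has values in $\LL_\r$, it equals $\lambda^{-1}\beta+\alpha+\lambda\bar\beta$.

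The coefficient of $\lambda^{-1}$ in the Maurer-Cartan equation is now (\ref{harm}), so $F(1)\cdot o$ is harmonic. As $D(1)=0$, we have $F(1)=e^{Z(1)}$, and this map is $u$.
\end{proof}

\subsection{Spaces of functions}
For a real Banach space $V$ and $N\geq0$, let $\CC^N(V)$ be the space of maps $h:\s^1\rightarrow V$ whose Fourier coefficients satisfy $\sum(1+|m|)^N\|\hat h(m)\|<\infty$. For $V=\m$ there are continuous inclusions $C^2\subset\CC^1$ and $\CC^3\subset C^3$.

A bounded $k$-linear map acts on these spaces by convolution, and its norm is multiplied by at most the $k$-th power of a constant. Summing Taylor series, we see that {\em composition with $\Gamma$ is a real analytic map from a neighbourhood of $0$ in $\CC^N(\LL\times\LL)$ to $\CC^N(\m)$}.

For a closed complex subspace $V\subset\WW$, let $\AA^N(V)$ be the space of sequences $f=(f[m])_{m\in\z}$ in $V$ with $\sum(1+|m|)^N\|f[m]\|<\infty$. This space does not depend on $t$. For each $t$ with $0<|t|<1$, its elements represent the functions
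\[
f[0]+\sum_{m>0}\left(f[m]z^m+f[-m]w^m\right)
\]
on $A_t$, which are continuous and holomorphic in the interior. The pointwise product corresponds to
\begin{equation}\label{prod}
(f*_tf')[m]=\sum_{a+b=m}t^{(|a|+|b|-|m|)/2}f[a]f'[b].
\end{equation}
This is a power series in $t$ whose coefficients are bilinear maps of norm at most $1$. It makes $\AA^N(\WW)$ a Banach algebra for every $|t|<1$, including $t=0$, and the product depends holomorphically on $t$. From now on, products and exponentials of sequences are taken with $*_t$. The operator $(\partial f)[m]=mf[m]$ is a bounded derivation from $\AA^1$ to $\AA^0$.

It follows that
\[
W(p,t)=e^{-p}\,\partial e^p=\sum_{k\geq0}\frac{(-\mathrm{ad}\,p)^k}{(k+1)!}\,\partial p\in\AA^0(\LL_-)
\]
is holomorphic in $p\in\AA^1(\LL_-)$ and $t$. By (\ref{prod}), $(f*_0f')[0]=f[0]f'[0]$. Since $(\partial e^p)[0]=0$, we get $W(p,0)[0]=0$. Hence there is a holomorphic map $R$ with values in $\LL_-$ such that
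\begin{equation}\label{R}
W(p,t)[0]=t\,R(p,t).
\end{equation}
This factor $t$ is what will compensate the length $2\ell$ of the neck.

Lastly, for $r\in\{1,1/2\}$, the restriction to the circle $|z|=r$ is
\[
(P^+_{r}f)(e^{i\vartheta})=f[0]+\sum_{m>0}\left(f[m]\,r^me^{im\vartheta}+f[-m]\,(t/r)^me^{-im\vartheta}\right).
\]
The restriction $P^-_r$ to $|w|=r$ is obtained by exchanging $f[m]$ and $f[-m]$. The operators $P^\pm_1:\AA^1\rightarrow\CC^1$ and $P^\pm_{1/2}:\AA^1\rightarrow\CC^3$ are bounded and depend holomorphically on $t$ for $|t|<1/8$.

\subsection{The Dirichlet problem}
\begin{theorem}\label{Th:neck}
There exist $\delta\in(0,1/8)$ and real analytic maps $\NN^+,\NN^-$ with values in $\CC^3(\m)$, defined on the set of
\[
(h^+,h^-,t,\eta,\varepsilon)\in\CC^1(\m)\times\CC^1(\m)\times\c\times\c\times\r
\]
whose five entries have norm less than $\delta$, with the following property. If
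\begin{equation}\label{phys}
t\neq0,\qquad \eta=\ell t,\qquad \varepsilon=1/\ell,
\end{equation}
then there is a unique harmonic map $u:A_t\rightarrow U$, continuous up to the boundary, which equals $h^+$ on $|z|=1$ and $h^-$ on $|w|=1$. Its restrictions to $|z|=1/2$ and $|w|=1/2$ are
\[
\NN^+(h^+,h^-,t,\eta,\varepsilon)\quad\hbox{and}\quad\NN^-(h^+,h^-,t,\eta,\varepsilon).
\]
In the interior of the neck, $u$ is a smooth function of the point and of $(h^+,h^-,t)$.
\end{theorem}
\begin{proof}
We look for $u$ as in Proposition \ref{Prop:DPW}, with $D=\varepsilon\hat D$. The unknown $(p,\hat D)$ lies in the real Banach space defined by
\[
p\in\AA^1(\LL_-),\quad p[0]\in\lambda^{-1}\m,\qquad \hat D\in\LL_\r,\quad \hat D(1)=0 .
\]
We regard $\hat D$ as a sequence concentrated at $m=0$. For the moment $t$, $\eta$ and $\varepsilon$ are independent. Consider the system
\begin{align}
\Pi\left(W(p,t)-i\varepsilon\,e^{-p}\hat De^p\right)[m]&=0\quad\hbox{for all }m\neq0,\label{E1}\\
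\Pi\left(\eta\,R(p,t)-i\,(e^{-p}\hat De^p)[0]\right)&=0,\label{E2}\\
\Gamma(\mp i\hat D,P^\pm_1p)&=h^\pm .\label{E3}
\end{align}
Its left hand sides take values, respectively, in the sequences of $\AA^0(\Pi\LL)$ with zero term at $m=0$, in $\Pi\LL$, and in $\CC^1(\m)^2$. By section 3.2 they are real analytic in $(p,\hat D,t,\eta,\varepsilon)$, and they vanish at the origin.

We claim that their differential with respect to $(p,\hat D)$ at the origin is an isomorphism. The linearizations of (\ref{E1}) and (\ref{E2}) are
\[
(m\,\Pi p[m])_{m\neq0}\qquad\hbox{and}\qquad-i\,\Pi\hat D .
\]
Since $\Pi p[0]=0$, they determine $\Pi p$ and $\Pi\hat D$ isomorphically. The two components of the condition $\hat D(1)=0$ are
\[
\hat D_0=-2\,\Re\sum_{k\geq2\ \mathrm{even}}\hat D_{-k},\qquad
\Re\hat D_{-1}=-\Re\sum_{k\geq3\ \mathrm{odd}}\hat D_{-k}.
\]
So the remaining unknowns are $H=\Im\hat D_{-1}\in\m$ and the coefficient of $\lambda^{-1}$ in $p$. We write this coefficient as $a+f^+(z)+f^-(w)$, where $a\in\m$ and $f^\pm$ are power series without constant term, with coefficients in $\m^\c$. By (\ref{dGamma}), and since $t=0$, these unknowns contribute
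\[
\left(2a+2H+2\,\Re f^+,\ 2a-2H+2\,\Re f^-\right)
\]
to the linearization of (\ref{E3}). This is an isomorphism onto $\CC^1(\m)^2$: the pair $(a,H)$ gives the two mean values, and $f^\pm$ give the other Fourier coefficients. The differential is therefore triangular with invertible diagonal blocks, which proves the claim.

By the analytic implicit function theorem, the system has a solution $(p,\hat D)$ which is a real analytic function of $(h^+,h^-,t,\eta,\varepsilon)$ near the origin, and vanishes there. For $\delta$ small enough we can define the real analytic maps
\[
\NN^\pm=\Gamma\left(\mp i(1-\varepsilon\log2)\hat D,\ P^\pm_{1/2}\,p\right).
\]

Suppose now that (\ref{phys}) holds, and put $D=\hat D/\ell$. By (\ref{R}), equation (\ref{E2}) divided by $\ell$ is the term $m=0$ of (\ref{pot}). The other terms of (\ref{pot}) are (\ref{E1}). As $|s|\leq\ell$, for $\delta$ small the map
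\begin{equation}\label{formula}
u=\Gamma\left(-i\,\frac{s}{\ell}\,\hat D,\ p\right)
\end{equation}
is defined on the whole of $A_t$, is continuous, and takes values in $U$. It is harmonic by Proposition \ref{Prop:DPW}, and it has the required boundary values by (\ref{E3}). On the circles $|z|=1/2$ and $|w|=1/2$ we have $s/\ell=\pm(1-\varepsilon\log2)$, so the restrictions of $u$ are $\NN^\pm$. The smooth dependence follows from (\ref{formula}), and the uniqueness from [JK].
\end{proof}

\section{The finiteness theorem}
We first describe the elements of $\KK$ that are close to a given limit.

\begin{proposition}\label{Prop:model}
Let $(\Sigma_k,u_k)$ be a sequence in $\KK$ which converges to $(\Sigma_\infty,u_\infty)$ as in Proposition \ref{Prop:cpt}. Then there are a set $\ZZ$ as in {\rm(O)} and elements $(\Sigma_y,u_y)\in\KK$, $y\in\ZZ$, such that:
\begin{enumerate}
\item every continuous path in $\ZZ$ which is $C^1$ outside a finite set gives a deformation;
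\item for all large $k$, $(\Sigma_k,u_k)$ is isomorphic to some $(\Sigma_y,u_y)$.
\end{enumerate}
If $\Sigma_\infty$ has no nodes, $\ZZ$ is the zero set of a real analytic function in a box, and it represents all the pairs $(\Sigma(\tau),u)\in\KK$ with $\tau$ small and $u$ close to $u_\infty$ in $C^3$.
\end{proposition}
\begin{proof}
Let $o_j$ be the image of the $j$-th node. Let $U_j$, $\delta_j$ and $\NN_j^\pm$ be the ball, the constant and the maps of section 3 at $o_j$. We shrink the coordinate discs until the following conditions hold:
\begin{itemize}
\item $u_\infty$ maps the $j$-th pair of discs into the ball of centre $o_j$ and radius $\rho/2$;
\item its restrictions to their boundary circles have $\CC^1$ norm less than $\delta_j/2$;
\item $u_k$ maps the whole $j$-th neck into $U_j$ for all large $k$.
\end{itemize}
The last one can be achieved by Proposition \ref{Prop:cpt},(2).

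Let $S$ be the normalization of $\Sigma_\infty$ minus the discs $|z_j|<1/2$ and $|w_j|<1/2$. It is a compact surface, possibly disconnected and with boundary, and it is contained in every $\Sigma(\tau,t)$ with $t$ small. We write the maps $S\rightarrow M$ near $u_\infty$ as $v=\exp_{u_\infty}\xi$, with $\xi\in C^{2,1/2}(S,u_\infty^*TM)$. Let $h_j^+$ and $h_j^-$ be the restrictions of $v$ to the circles $|z_j|=1$ and $|w_j|=1$, which lie in the interior of $S$.

We take $q=(\tau,(t_j,\eta_j,\varepsilon_j)_{j=1}^\nu)$ as independent parameters, and consider the equations
\begin{align}
&v\hbox{ is harmonic on }S\hbox{ for the complex structure given by }\tau,\label{T1}\\
&v|_{|z_j|=1/2}=\NN_j^+(h_j^+,h_j^-,t_j,\eta_j,\varepsilon_j),\quad
v|_{|w_j|=1/2}=\NN_j^-(h_j^+,h_j^-,t_j,\eta_j,\varepsilon_j).\label{T2}
\end{align}
We carry the tension field back to $u_\infty^*TM$ by parallel transport, and read (\ref{T2}) in the normal coordinates at $o_j$. The system becomes $\mathcal F(\xi,q)=0$, where $\mathcal F$ takes values in the product of $C^{0,1/2}(S,u_\infty^*TM)$ and a space of $C^{2,1/2}$ functions on $\partial S$. The map $\mathcal F$ is real analytic near the origin. This follows from Theorem \ref{Th:neck} and from the analyticity of composition with analytic functions on H\"older spaces.

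For large $k$, the restriction of $u_k$ to $S$ gives a solution $(\xi_k,q_k)$, where $\eta_j$ and $\varepsilon_j$ are determined by (\ref{phys}). Indeed, on the $j$-th neck $u_k$ takes values in $U_j$, so it is the map of Theorem \ref{Th:neck}. We have $(\xi_k,q_k)\rightarrow0$, and in particular $\mathcal F(0,0)=0$.

The differential $d_\xi\mathcal F$ at the origin is the sum of two operators. The first one is the Jacobi operator of $u_\infty$ together with the Dirichlet boundary values, and it is Fredholm. The second one comes from the $\NN_j^\pm$. It factors through $\CC^3\subset C^3\subset C^{2,1/2}$, so it is compact. Hence $d_\xi\mathcal F$ is Fredholm.

By the Lyapunov-Schmidt reduction there are a compact box $B$ around the origin of $\ker d_\xi\mathcal F\times\{q\}$, a real analytic map $y\mapsto(\xi(y),q(y))$ and finitely many real analytic equations in $y$, all defined near $B$, with this property. The solutions $y\in B$ of these equations give solutions of $\mathcal F=0$, and every solution close enough to the origin arises in this way. We take $B$ so small that $v$ maps the annuli $1/2\leq|z_j|\leq1$ and $1/2\leq|w_j|\leq1$ into $U_j$.

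We add one more real analytic equation, which depends on the class $\KK$. In the cases (a) and (b) it is
\[
\int_\Delta\left(|\langle v_z,v_z\rangle|^2+|\omega(v_z,v_{\bar z})|^2\right)|dz|^2=0,
\]
where $z$ is the coordinate of $\Delta$ and $\omega=0$ in the case (a). In the case (c) we ask that $\Sigma(\tau,t)$ and $\Sigma_0$ define the same point of the compactified moduli space. This is an analytic condition, because forgetting the marked points (all but one if $g=1$) and stabilizing is a holomorphic map. If $g=0$ no condition is needed.

Let $\ZZ$ be the set of $y\in B$ which satisfy all these equations and, for each $j$,
\[
t_j\neq0,\qquad \varepsilon_j\log|t_j|=-2,\qquad \varepsilon_j\eta_j=t_j .
\]
These conditions are (\ref{phys}). The set $\ZZ$ is of the type described in (O).

Given $y\in\ZZ$, put $\Sigma_y=\Sigma(\tau,t)$. On its $j$-th neck, take the harmonic map of Theorem \ref{Th:neck} with boundary values $h_j^\pm$. By (\ref{T2}), it agrees with $v$ on both boundary circles of each of the annuli $1/2\leq|z_j|\leq1$ and $1/2\leq|w_j|\leq1$. By [JK], it agrees with $v$ on these annuli. So the pieces define a harmonic map $u_y:\Sigma_y\rightarrow M$.

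In the cases (a) and (b), $\Theta(u_y)$ and $u_y^*\omega$ vanish on $\Delta$. They are real analytic and $\Sigma_y$ is connected, so they vanish everywhere. Thus $(\Sigma_y,u_y)\in\KK$ in all cases. For large $k$ the solution $(\xi_k,q_k)$ comes from a point $y_k\in\ZZ$, and $u_{y_k}=u_k$. This proves (2). The same argument proves the last assertion of the Proposition.

To prove (1), choose a continuous determination of each $\log t_j$ along the path. We identify the surfaces $\Sigma_y$ with a fixed surface by diffeomorphisms which are the identity on $S$ and depend smoothly on the $\log t_j$. The complex structures then depend smoothly on $y$. So do the maps, by the analyticity of $\xi(y)$ on $S$ and by Theorem \ref{Th:neck} in the interior of the necks. Hence the path gives a deformation.
\end{proof}

\begin{theorem}\label{Th:finite}
Let $M$ be a compact locally symmetric space, $\KK$ any of the classes {\rm(a)}, {\rm(b)}, {\rm(c)}, and $A>0$. Then the elements of $\KK$ with energy at most $A$ form finitely many deformation classes. In particular:
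\begin{enumerate}
\item The compact branched minimal surfaces of $M$ of a given topological type, orientable or not, have only finitely many areas in $(0,A]$.
\item The harmonic maps from a given compact Riemann surface into $M$ have only finitely many energies in $[0,A]$.
\end{enumerate}
\end{theorem}
\begin{remark}
{\rm The topological restriction in (1) cannot be removed. The areas of Lawson's surfaces $\xi_{g,1}\subset\s^3$ [L] converge to $8\pi$ from below as $g\rightarrow\infty$ (see [HHT]). The local symmetry of $M$ is used only in Theorem \ref{Th:neck}. The proof gives no effective bound for the number of classes.}
\end{remark}
\begin{proof}
Suppose that there is a sequence $(\Sigma_k,u_k)$ in $\KK$ with $E(u_k)\leq A$ whose terms lie in pairwise different deformation classes. By Propositions \ref{Prop:cpt} and \ref{Prop:model}, infinitely many terms are represented by points of one set $\ZZ$. By (O), two of these points are joined in $\ZZ$ by a continuous path which is $C^1$ outside a finite set. The corresponding terms are then in the same deformation class, a contradiction.

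Since the energy is constant on each class, we obtain (2), and also (1) for orientable surfaces. For a non orientable surface we pass to the oriented double covering, which has twice the area.
\end{proof}

\begin{remark}
{\rm A metric on a compact orientable surface which is extremal for the functional $\lambda_k\cdot\mathrm{Area}$ is, after scaling so that $\lambda_k=2$, induced by a minimal immersion in a unit sphere by $\lambda_k$-eigenfunctions [EI]. The dimension of the sphere [Be] and the area [K] are bounded in terms of $k$ and the genus. So Theorem \ref{Th:finite} shows that {\em this functional has only finitely many extremal values}.}
\end{remark}

\section{Minimal Lagrangian surfaces and calibrated cones}
A pseudoholomorphic curve is called {\em simple} if it is not constant and is not a multiple cover. Every non constant compact pseudoholomorphic curve is a branched covering of a simple one. The following theorem of Zhang [Z, Theorem 1.1] answers a question of Doan and Walpuski [DW].
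\begin{quote}
(Z) {\em In a compact almost Hermitian manifold, the genus of a compact connected simple pseudoholomorphic curve is bounded by a quadratic function of its area, which depends only on the ambient manifold.}
\end{quote}

\subsection{The area spectrum}
\begin{theorem}\label{Th:Lag}
Let $M$ be a compact locally symmetric K\"ahler surface, for instance $\s^2\times\s^2$ or $\c\mathbb{P}^2$, and let $A>0$. The compact minimal Lagrangian surfaces immersed in $M$ with area at most $A$, orientable or not, have finitely many topological types and finitely many areas. The oriented ones form finitely many classes under deformation through branched minimal Lagrangian surfaces.
\end{theorem}
\begin{proof}
By Theorem \ref{Th:finite}, and passing to double coverings, it suffices to bound the genus of an oriented minimal Lagrangian immersion $\Phi:\Sigma\rightarrow M$ in terms of its area. We use the twistor lift (see [ES]).

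Let $J$ be the complex structure of $M$. Let $Y\rightarrow M$ be the circle bundle of the $(2,0)$-forms $\Omega$ with $|\Omega(e_1,e_2)|=1$ on unitary frames. On the horizontal space of $Y$ at $\Omega$, the formula $\langle Iv,v'\rangle=\Re\,\Omega(v,v')$ defines an orthogonal complex structure $I$. We extend it to $Y\times\s^1$ by a rotation of angle $\pi/2$ in the plane tangent to the two circles. This makes $Y\times\s^1$ a compact almost Hermitian manifold.

Along $\Phi$ there is a unique section $\Omega$ of $Y$ with $\Omega(e_1,e_2)=1$ for every oriented orthonormal frame $\{e_1,e_2\}$ of $\Sigma$. Let $\sigma$ be the second fundamental form and $H$ the mean curvature vector of $\Phi$. Since $\langle\sigma(\cdot,\cdot),J\cdot\rangle$ is symmetric,
\[
(\nabla_v\Omega)(e_1,e_2)=-i\sum_{a=1}^2\langle\sigma(v,e_a),Je_a\rangle=-2i\langle H,Jv\rangle=0 .
\]
So the section is horizontal, and $Ie_1=e_2$. It defines an immersed pseudoholomorphic curve in $Y\times\{1\}$ with the same area as $\Phi$.

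This curve covers a simple one, whose genus is bounded by (Z). The covering is unbranched, because the curve is immersed. Its degree is bounded, because the areas of the non constant curves have a positive lower bound. Hence the genus of $\Sigma$ is bounded.
\end{proof}

\subsection{Densities of calibrated currents}
The sphere $\s^6\subset\r^7$ has the nearly K\"ahler structure $J_xv=x\times v$ given by the cross product. A three-dimensional cone of $\r^7$ is associative if and only if its link is calibrated by the Hermitian form of $\s^6$. The special Lagrangian cones of $\c^3\subset\r^7$ are associative.

\begin{theorem}\label{Th:density}
There is a set $\mathcal S\subset[1,\infty)$, which meets each bounded interval in a finite set, with the following property. Let $T$ be an associative integral current in a $G_2$-manifold, or a special Lagrangian integral current in a Calabi-Yau threefold. Then the density of $T$ at every point of $\mathrm{spt}\,T\setminus\mathrm{spt}\,\partial T$ belongs to $\mathcal S$. In particular, it takes finitely many values on each compact subset of $\mathrm{spt}\,T\setminus\mathrm{spt}\,\partial T$.
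\end{theorem}
\begin{proof}
The non constant compact pseudoholomorphic curves of $\s^6$ are branched minimal surfaces, so their area is at least $4\pi$. By (Z) and Theorem \ref{Th:finite}, the simple ones have finitely many areas below each bound. Let $\mathcal S$ be the set of all non empty finite sums, with repetitions allowed, of these areas divided by $4\pi$. It meets each bounded interval in a finite set.

A tangent cone of $T$ is an associative cone of $\r^7$. Its link is an integral $2$-cycle of $\s^6$ calibrated by the Hermitian form, and the density is the mass of the link divided by $4\pi$. By the regularity theorem of De Lellis, Spadaro and Spolaor [DSS] (see also [DW], and [BR] for the special Lagrangian case), such a cycle is a finite sum of compact simple pseudoholomorphic curves with positive integer multiplicities. So the density belongs to $\mathcal S$. The last assertion follows because the density is upper semicontinuous, hence bounded on compact sets.
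\end{proof}

\subsection{Conformal structures}
The Gauss maps of Lawson's surfaces are minimal Lagrangian surfaces of $\s^2\times\s^2$ of every genus [CU, section 4.3]. Bryant [Br] proved that every compact Riemann surface has a conformal minimal immersion in $\s^4$. The next result shows that the analogous statement fails for minimal surfaces of $\s^3$ and for minimal Lagrangian surfaces of $\s^2\times\s^2$.

\begin{theorem}\label{Th:conf}
Let $g\geq1$. The Riemann surfaces of genus $g$ which admit a conformal minimal Lagrangian immersion in $\s^2\times\s^2$ form a set of measure zero in Teichm\"uller space. The same is true of those which admit a conformal minimal immersion in $\s^3$.
\end{theorem}
\begin{proof}
The Gauss map of a conformal minimal immersion in $\s^3$ is a conformal minimal Lagrangian immersion in $\s^2\times\s^2$ [CU, section 4.3]. So it is enough to prove the first assertion.

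Let $\Phi=(\phi,\psi):\Sigma\rightarrow\s^2\times\s^2$ be such an immersion. We need three facts from [CU, sections 2 and 4.2]. The map $\phi:\Sigma\rightarrow\s^2$ is harmonic. It satisfies $|d\phi|^2=1$ for the metric induced by $\Phi$. And $\Theta(\phi)$ vanishes identically only if $\Phi$ covers a totally geodesic sphere. As $g\geq1$, it follows that
\begin{equation}\label{half}
E(\phi)=\tfrac12\,\mathrm{Area}(\Phi),\qquad \Theta(\phi)\not\equiv0 .
\end{equation}

We apply Proposition \ref{Prop:model} to the class (b) and the constant sequence $(\Sigma,\Phi)$. We mark one point if $g=1$ and none otherwise, so that $\tau$ is a local coordinate of Teichm\"uller space. If the box is small enough, all the maps $\Phi_y=(\phi_y,\psi_y)$, $y\in\ZZ$, are immersions and satisfy (\ref{half}).

The set $\ZZ$ is a finite union of connected analytic submanifolds. The area is constant on each of them, and by (\ref{half}) so is $E(\phi_y)$. Now we apply (\ref{first}) to the harmonic maps $\phi_y$. It shows that the differential of $y\mapsto\tau$ on each submanifold takes values in the real hyperplane
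\[
\Re\int_\Sigma\Theta(\phi_y)\,\mu=0 .
\]
This hyperplane is proper because $\Theta(\phi_y)\not\equiv0$. By Sard's theorem, the image of $\ZZ$ in Teichm\"uller space has measure zero.

The pairs formed by a complex structure and a conformal minimal Lagrangian immersion of a fixed surface are a separable metric space for the $C^\infty$ topology. All the pairs near $(\Sigma,\Phi)$ are represented in $\ZZ$, after a reparametrization close to the identity. Countably many such neighbourhoods cover the space, and the Theorem follows.
\end{proof}

\end{document}
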